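\documentclass[reqno,12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\T}{\mathbb T}
\newcommand{\bH}{\mathbb H}\newcommand{\cS}{\mathcal S}
\newcommand{\lm}{\lambda}\newcommand{\Om}{\Omega}
\newcommand{\vk}{\varkappa}\newcommand{\pa}{\partial}
\newcommand{\wt}{\widetilde}\newcommand{\wh}{\widehat}
\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title[Almost periodicity for the ILW equation]
{Almost periodicity for the intermediate long wave equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Lax operator of the intermediate long wave equation with a real
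periodic potential of any size in $H^s$, $s>-\frac12$. One of its infinitely
many Floquet multipliers is simple and analytic on a half-plane slit along
the spectrum. With its help we attach a norming phase to each bounded
component of the spectrum. The spectrum and the phases determine the
potential, and the phases move linearly under the flow. Consequently, every
solution in $H^s$, $-\frac12<s\le0$, is almost periodic in time.
\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
The intermediate long wave equation on the circle (below the ILW)
\begin{equation}\label{ilw}
u_t=\pa_x\big(D\coth(\delta D)u-u^2\big),\qquad D=-i\pa_x,\quad
x\in\T=\R/2\pi\Z,
\end{equation}
with real $u$ and depth $\delta>0$, has the {\it Lax operator}
\[
L=D+h^{-1}e^{-hD}-u,\qquad h=2\delta .
\]
The usual form of the ILW contains an extra term $\delta^{-1}u_x$, which is
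removed by adding a constant to $u$. The ILW connects the KdV equation
($\delta\to0$) with the Benjamin--Ono equation ($\delta\to\infty$).

For both limiting equations the solutions on the circle are almost periodic
in time. For KdV this is due to McKean and Trubowitz \cite{MT76} and, in
$H^{-1}$, to Kappeler and Topalov \cite{KT06}. For Benjamin--Ono it is due to
G\'erard and Kappeler \cite{GK21} and, in $H^s$ with $s>-\frac12$, to
G\'erard, Kappeler and Topalov \cite{GKT23}. The goal of this paper is to
prove the same for every finite depth.

Less is known about the ILW itself, see the survey \cite{S19}. Its
integrability was found in the early eighties, see \cite{KAS82} and
\cite{AFSS82}. The Cauchy problem was solved for smooth data in
\cite{ABFS89} and in $L^2$ in \cite{CLOP24}, and it is ill-posed in $H^s$ for
$s<-\frac12$ \cite{CFLOP24}. The strongest results we know are the following
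two. We use both of them.

\smallskip\noindent
(A) (Gassot and Laurens \cite{GL25}.) The ILW is globally well-posed in
$H^s(\T)$ for $s>-\frac12$. That is, the flow on smooth data extends to a
continuous map $H^s\to C([-T,T],H^s)$ for every $T$.

\noindent
(B) (Harrop-Griffiths, Killip and Visan \cite{HKV25}.) Let $-\frac12<s\le0$.
If a set of smooth data is bounded and equicontinuous in $H^s(\T)$, that is,
precompact, then so is the union of their orbits.

\smallskip\noindent
The above form of $L$ is also taken from \cite{HKV25}. Thus the orbits are
precompact. As far as we know, their almost periodicity has been open, and no
inverse spectral theorem for general periodic $u$ has been available.

A Floquet problem with more than two multipliers is also studied in the paper of Badanin and Korotyaev \cite{BK24} on the
third order Lax operator of the good Boussinesq equation, which continues
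McKean's work \cite{McK81}. For small coefficients they separate one simple
analytic multiplier from the others by diagonal dominance. They then analyze
the direct and the transposed equations together, and use this multiplier to
define the norming constants which complete the spectral data. A simple analytic
multiplier and the transposed equation also appear in our analysis of $L$.

There are two obstacles. First, $Ly=\lm y$ is a differential-difference
equation with infinitely many multipliers, and $u$ is large. Diagonal
dominance works only at high energy. We separate one multiplier at all
energies by observing that the Floquet problem is self-adjoint on {\it two}
lines of quasimomenta. Second, no oscillation theory is at hand to locate the
divisor. We replace the divisor by a measure, its average, and count it with
the help of the transposed solution.

The use of characters of a slit domain as angles, and of a Cauchy theorem in
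such a domain to prove uniqueness, comes from Sodin and Yuditskii
\cite{SY97}. Complex quasimomenta exclude flat bands as in Thomas \cite{T73}.

\subsection{The multiplier}
All potentials are real. Introduce the operators
\[
L(k)=D+k+h^{-1}e^{-h(D+k)}-u,\qquad k\in\C,
\]
on $L^2(\T,\frac{dx}{2\pi})$, whose norm and scalar product are $\|\cdot\|$
and $\lan\cdot,\cdot\ran$. If $L(k)\phi=\lm\phi$, then $\psi=e^{ikx}\phi$ is a
{\it Floquet solution} with the {\it multiplier} $\tau=e^{2\pi ik}$. The
spectrum of $L$ on the line is
$\sigma=\bigcup_{k\in\R}\sigma(L(k))\subset\R$. Put
\[
\bH=\{\Im\lm>-\pi/h\},\qquad \Lambda=\pa\bH,\qquad \Om=\bH\setminus\sigma,
\qquad \cS=\{-\pi/h<\Im k<0\}.
\]

\begin{theorem}\label{T1}
Let $u\in H^s(\T)$, $s>-\frac12$. For each $\lm\in\Om$ there is exactly one
multiplier $\tau(\lm)=e^{2\pi ik(\lm)}$ with $k(\lm)\in\cS$. It is simple and
analytic in $\Om$. The function $\tau$ is determined by the set $\sigma$.
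\end{theorem}

\subsection{Norming phases}
Choose locally a branch of $k(\lm)$ and an analytic non-zero eigenvector
$\phi(\lm)$. The measure
\[
\vk=\frac1{2\pi}\Delta\log\|\phi(\lm)\|\ge0
\]
on $\Om$ does not depend on these choices. In \cite{BK24} the divisor consists
of the points where a Floquet solution vanishes at $x=0$. The measure $\vk$ is
the mean of the corresponding set of zeros when evaluation at $0$ is replaced
by a Gaussian random functional. Let $G$ be the Green function of $\Om$, and let
\[
P(\lm)=\int_\Om G(\lm,\zeta)\,d\vk(\zeta).
\]
We shall see that $P$ is finite, so $\log\|\phi\|+P$ is harmonic. Multiplying
$\phi$ by an analytic function, we achieve
\begin{equation}\label{norm}
\|\phi\|=e^{-P}.
\end{equation}
Such a {\it normalized} eigenvector is locally unique up to a constant of
modulus one. Hence continuation along a closed curve $\gamma\subset\Om$
multiplies $\psi=e^{ikx}\phi$ by a number $e^{i\theta_\gamma(u)}$. Let
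$\sigma_j$, $j\in J$, be the bounded components of $\sigma$. The {\it norming
phase} $\theta_j\in\T$ is $\theta_\gamma$ for a loop around $\sigma_j$ alone.
The phases $\theta_j$ determine all $\theta_\gamma$.

\begin{theorem}\label{T2}
Let $s>-\frac12$.

i) The phases are well defined for each $u\in H^s(\T)$. If $u_n\to u$ in $H^s$
and $\gamma\subset\Om(u)$, then $\theta_\gamma(u_n)\to\theta_\gamma(u)$.

ii) Two potentials in $H^s(\T)$ with the same spectrum and the same norming
phases coincide.
\end{theorem}

\subsection{Solutions of the ILW}
We formulate the main result.

\begin{theorem}\label{T3}
Let $u(t)$ be the solution of \eqref{ilw} with $u(0)\in H^s(\T)$,
$s>-\frac12$.

i) The spectrum does not depend on $t$, and there are real $\omega_j$ such that
\[
\theta_j(u(t))=\theta_j(u(0))+\omega_jt,\qquad j\in J,\quad t\in\R .
\]

ii) If $s\le0$, then $t\mapsto u(t)$ is Bohr almost periodic in $H^s(\T)$.
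For $s>0$ the same holds whenever the orbit is precompact in $H^s(\T)$.
\end{theorem}

\noindent{\bf Remark.} 1) There is no restriction on the size of the data or on
the depth. By \cite{CFLOP24} there is no continuous flow for $s<-\frac12$.

\noindent 2) If $\sigma$ has $N<\infty$ gaps, the proof shows that $u(t)$ is
quasi-periodic with at most $N$ frequencies. If $\sigma$ has no gaps, then
Theorem~\ref{T2} applied to the translates of $u$ shows that $u$ is constant.
This is an analogue of Borg's theorem.

\noindent 3) We do not describe which spectra and phases occur, and we do not
prove precompactness of orbits for $s>0$.

\section{The simple multiplier}

\subsection{The operators $L(k)$}
In Sections 2--4 we may assume $-\frac12<s<0$. Put
$\alpha=\frac14-\frac s2<\frac12$. The Sobolev product estimate gives
\begin{equation}\label{prod}
|\lan uf,g\ran|\le C\|u\|_{H^s}\|f\|_{H^\alpha}\|g\|_{H^\alpha}.
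\end{equation}
Let $X$ be the space with the norm
$\big(\sum(1+|j|+e^{-hj})|\wh f_j|^2\big)^{1/2}$. Put
\[
E=e^{-hD},\quad z=h^{-1}e^{-hk},\quad \mu=\lm-k,\qquad
A(k,\lm)=L(k)-\lm=D-\mu+zE-u .
\]
By \eqref{prod}, $u:X\to X^*$ is compact. Hence $A:X\to X^*$ is an entire
family of Fredholm operators of index zero, continuous in $u$. This defines
$L(k)$. We have
\[
A(k+1,\lm)=e^{-ix}A(k,\lm)e^{ix},\qquad A(k,\lm)^*=A(\bar k,\bar\lm),\qquad
\pa_kA=1-hzE .
\]
The strip $\cS$ corresponds to $\Im z>0$. If $A\phi=0$ or $A^*\phi=0$, then the
imaginary part of $\lan A\phi,\phi\ran=0$ gives
\begin{equation}\label{im}
\Im z\,\|E^{1/2}\phi\|^2=\Im\mu\,\|\phi\|^2 .
\end{equation}

For real $k$ the operator $L(k)$ is self-adjoint. Its eigenvalues
$\lm_n(k)\ge cn-C$ are continuous and periodic in $k$. Thus $\sigma$ is closed
and bounded below, and it has $O(r)$ end points in $[-r,r]$, uniformly on
bounded sets of $u$. For $\Im k=-\pi/h$ we have $z<0$, and then $L(k)-k$ is
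self-adjoint. Therefore
\begin{equation}\label{res}
\|A(k,\lm)^{-1}\|\le 1/\dist(\lm,\pa\Om),\qquad k\in\pa\cS,\quad\lm\in\Om .
\end{equation}
We call $k$ a {\it characteristic value} if $A(k,\lm)$ is not invertible. Its
multiplicity is understood as in \cite{GS71}.

\begin{lemma}\label{L1}
i) For $\lm\in\Om$ there is exactly one characteristic value $k(\lm)\in\cS$
modulo $\Z$, and it is simple. Locally, $k(\lm)$ and the residue $R(\lm)$ of
$A(\cdot,\lm)^{-1}$ at $k(\lm)$ are analytic in $\lm$ and continuous in
$(\lm,u)$.

ii) We have $R=\lan\cdot,\phi^*\ran\phi\ne0$, where $A\phi=0$, $A^*\phi^*=0$, and
\begin{equation}\label{ids}
\lan\phi,\phi^*\ran=k',\qquad -hz\lan E\phi,\phi^*\ran=\mu',\qquad
|k'|\le\|R\|\le \frac C{\dist(\lm,\pa\Om)},
\end{equation}
with $'=d/d\lm$ and $C=C(h)$.
\end{lemma}

\begin{proof}
i) For $\lm\in\Om$ there are no characteristic values on $\pa\cS$. By the
operator Rouch\'e theorem \cite{GS71}, their number in $\cS/\Z$ is locally
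constant in $(\lm,u)$. The domain $\Om$ is connected and contains $\C_+$ for
every $u$. So it suffices to take $u=0$ and one point $\lm\in\C_+$.

In this case we count the roots $z\in\C_+$ of $z-h^{-1}\log(hz)=\lm$. The
derivative $1-1/(hz)$ of the left side has positive imaginary part, so the left
side is univalent in $\C_+$. It takes values in $\C_+$ at $z=iy$ for large $y$.
Hence the number is one. Analyticity and continuity follow from simplicity.

ii) At a simple characteristic value the residue has the stated form, with
$\lan\pa_kA\,\phi,\phi^*\ran=1$. Differentiating $A(k(\lm),\lm)\phi=0$ and
pairing with $\phi^*$, we get $\lan\phi,\phi^*\ran=k'$. Since $\mu'=1-k'$, the
second identity follows.

The operator $e^{ikx}A(k,\lm)^{-1}e^{-ikx}$ on $L^2(0,2\pi)$ is 1-periodic in
$k$. Integrate it over the boundary of a period of $\cS$. The vertical sides
cancel, and \eqref{res} gives the upper bound for $\|R\|$.
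\end{proof}

From now on $z$ and $\mu$ are taken at $k=k(\lm)$. Introduce the single-valued
harmonic functions
\begin{equation}\label{vm}
v=-\Im k\in(0,\pi/h),\qquad m=\Im\mu=\Im\lm+v .
\end{equation}
Then $\arg z=hv$, and $m>0$ by \eqref{im}.

\subsection{Boundary behavior}
We count the two sides of $\sigma$ as different parts of $\pa\Om$.

\begin{lemma}\label{L2}
i) If $\lm_0\in\pa\Om$, then all characteristic values in $\overline\cS$ lie on
the edge $\Im k=\Im\lm_0$.

ii) Near each point of $\pa\Om$ the function $k$ maps $\Om$ conformally onto a
half-disc with diameter on $\pa\cS$. In this coordinate $\lm$ and the rank one
projection $\Pi=R/k'$ continue analytically to the whole disc. On the diameter
$\Pi$ is orthogonal and $d\lm/dk$ is real. This derivative vanishes only at the
end points of $\sigma$, where its zero is simple.

iii) For real $k$, the boundary values of $\phi$ with this quasimomentum give a
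complete system of eigenvectors of $L(k)$.
\end{lemma}

\begin{proof}
By self-adjointness, $A(\cdot,\lm_0)$ is invertible on the opposite edge of
$\cS$. So its characteristic values are isolated. Let $k_0$ be one of them on
the edge $\Im k=\Im\lm_0$. By Rellich's theorem \cite[Ch.~VII]{Ka66}, the
eigenvalues of $L(k)$ near $\lm_0$ form analytic branches with analytic rank one
projections, which are orthogonal on the edge. No branch is constant. A branch
which takes the value $\lm_0$ to order $n$ maps a half-disc in $\cS$ over a
sector of angle $n\pi$ at $\lm_0$. By Lemma~\ref{L1}, these sectors cover each
point of $\Om$ at most once.

Let $\lm_0\in\sigma$. Then there is at least one sector. A characteristic value
inside $\cS$ would persist for all $\lm$ near $\lm_0$, and the points of this
sector would be covered twice. This proves i) on $\sigma$. On $\Lambda$ it
follows from \eqref{im}, which gives $\Im\lm>\Im k$ for $k\in\cS$.

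By i), $k(\lm)$ approaches the points $k_0$ modulo $\Z$ as $\lm\to\lm_0$. So the
sectors cover all of $\Om$ near $\lm_0$. On $\sigma$ their total angle is
$2\pi$. Either there are two branches with $n=1$, one for each side of $\sigma$,
or there is one with $n=2$, and then $\lm_0$ is an end point. On $\Lambda$ the
sectors lie in $\bH$, so there is one branch, with $n=1$. This proves ii). Every
Rellich branch has been accounted for, which gives iii).
\end{proof}

In particular, $v=0$ on $\sigma$, $v=\pi/h$ on $\Lambda$, and $m=0$ on $\pa\Om$.
On $\Lambda$ the characteristic value is simple, so $R$ is non-zero and
continuous in $(\lm,u)$ up to $\Lambda$.

\subsection{High energy asymptotics}

\begin{lemma}\label{L3}
Let $\lm=iy$, $y\to+\infty$, and choose the branch of $k$ for which
$e^{-h/2}\le|z|/y\le e^{h/2}$. Then, uniformly on bounded sets of $H^s$,
\[
z=iy(1+o(1)),\qquad k'=-\frac{1+o(1)}{hz},\qquad \mu'\to1,\qquad
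\frac{\phi}{\wh\phi_0}\to1,\qquad\frac{\phi^*}{\wh\phi^*_0}\to1,
\]
where the last two limits hold in the norm $\|f\|+\|E^{1/2}f\|$.
\end{lemma}

\begin{proof}
The symbol of $A+u$ is $a_j=j-\mu+ze^{-hj}$, and $\mu=iy+O(\log y)$. For $j\ne0$
the number $|z|e^{-hj}/y$ lies outside $(e^{-h/2},e^{h/2})$. Fix a small
$\epsilon>0$ and consider separately $|j|\le\epsilon y$, $j>\epsilon y$ and
$j<-\epsilon y$. We obtain
\[
|a_j|\ge cyw_j,\qquad w_j=1+|j|/y+e^{-hj},\qquad j\ne0 .
\]
Put $\|f\|_y^2=\sum w_j|\wh f_j|^2$, so that
$\|f\|_{H^\alpha}\le Cy^\alpha\|f\|_y$. The equations
$a_j\wh\phi_j=\wh{(u\phi)}_j$ and \eqref{prod} give
\[
\|\phi-\wh\phi_0\|_y\le Cy^{2\alpha-1}\|\phi\|_y,\qquad
|z-\mu|\,|\wh\phi_0|\le Cy^{\alpha}\|\phi\|_y .
\]
This proves the asymptotics of $\phi$ and $z$. The proof for $\phi^*$ is the
same. Now \eqref{ids} yields $\mu'=-hzk'(1+o(1))$, and $\mu'+k'=1$ gives the rest.
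\end{proof}

\noindent{\bf Proof of Theorem \ref{T1}.}
Only the last statement remains. The bounded harmonic function $v$ is determined
by its boundary values, hence by $\sigma$. This determines $k$ up to a real
constant. The asymptotics of $z$ fix the constant modulo $\Z$. \qed

\section{Norming phases}

\subsection{Counting results}
Put $Y(\lm)=\Im\lm+\pi/h$.

\begin{lemma}\label{L4}
For large $r$, uniformly for $u$ in a compact subset of $H^s$,
\begin{equation}\label{count}
\vk\{|\lm|\le r\}\le Cr,\qquad
\int_{|\lm|\ge r}\frac{Y(\lm)}{|\lm|^2}\,d\vk\le\frac{C\log r}r .
\end{equation}
\end{lemma}

\begin{proof}
Let $\ell=\log\|R\|=\log\|\phi\|+\log\|\phi^*\|$. The transposed solution
$\phi^*$ is antianalytic in $\lm$, so $\log\|\phi^*\|$ is subharmonic. Hence
$\Delta\ell\ge2\pi\vk$.

Near $\pa\Om$ we have $\ell=\log|k'|+\log\|\Pi\|$. The smooth function
$\log\|\Pi\|\ge0$ vanishes on $\pa\Om$, and $k'$ is real there. Thus the normal
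derivative of $\ell$ vanishes on $\pa\Om$. At an end point $e$ of $\sigma$, the
function $\ell+\frac12\log|\lm-e|$ is smooth in the coordinate $k$. Let
$\chi\in C^{1,1}$ have compact support in $\overline\bH$, and let it depend only
on $\Re\lm$ for $\Im\lm\le0$. Green's formula gives
\begin{equation}\label{green}
\int_\Om\chi\,\Delta\ell=\int_\Om\ell\,\Delta\chi+\pi\sum_e\chi(e).
\end{equation}

Fix $\lm_*$ such that $\lm_*+2<\inf\sigma$ for all $u$ under consideration. Put
\[
\rho=\big((\Re\lm-\lm_*)^2+(\Im\lm)_+^2\big)^{1/2},\qquad
\chi=\int_\rho^\infty\eta_0(t)\,\eta_1(t/r)\,\frac{dt}t .
\]
Here the smooth function $\eta_0$ increases from 0 to 1 on $[\frac12,1]$, the
smooth function $\eta_1$ decreases from 1 to 0 on $[2,3]$, and both are constant
elsewhere. Then $\chi\ge\log2$ for $\rho\le r$, and $\sum_e\chi(e)\le Cr$.

For $\rho\le1$ both $\ell$ and $\Delta\chi$ are bounded, uniformly in $r$ and
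$u$. For $\rho\ge1$ direct calculation gives $0\le\Delta\chi\le C\rho^{-2}$,
while $\ell\le\log^+(C/\dist(\lm,\R\cup\Lambda))$ by \eqref{ids}. Hence
$\int\ell\,\Delta\chi\le C$, and \eqref{green} yields the first estimate.

The first estimate implies the second one for the part $\Im\lm\le2$. In the
half-plane $\Im\lm>1$, with Green function $G_1$, the subharmonic function
$\ell$ is bounded above. The Riesz decomposition and Lemma~\ref{L3} give
\[
\int G_1(ir/2,\lm)\,d\vk(\lm)\le C-\ell(ir/2)\le C-\log|k'(ir/2)|\le C\log r .
\]
It remains to note that $G_1(ir/2,\lm)\ge crY(\lm)/|\lm|^2$ for $|\lm|\ge r$,
$\Im\lm\ge2$.
\end{proof}

\subsection{Normalized eigenvectors}

\begin{lemma}\label{L5}
i) The function $P$ is finite and tends to zero at each point of $\pa\Om$. As
$r\to\infty$,
\begin{equation}\label{means}
\frac1{r^2}\iint_{\Om\cap\{|\lm|<r\}}P=o(r),\qquad
\frac1r\int_r^{2r}P(iy)\,dy=o(r).
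\end{equation}

ii) A normalized eigenvector continues analytically across $\pa\Om$ in the
coordinate $k$. On $\pa\Om$ it satisfies $\|\phi\|=1$ and $\phi^*=k'\phi$.
\end{lemma}

\begin{proof}
i) We have
\[
G(\lm,\zeta)\le G_\bH(\lm,\zeta)
=\frac12\log\Big(1+\frac{4Y(\lm)Y(\zeta)}{|\lm-\zeta|^2}\Big).
\]
The density of $\vk$ is smooth in $\Om$, and it is smooth up to the boundary in
the coordinate $k$. Together with \eqref{count}, this gives finiteness and the
boundary values. Each of the two means in \eqref{means}, applied to
$G_\bH(\cdot,\zeta)$, is at most $CrY(\zeta)/(r^2+|\zeta|^2)$. So \eqref{means}
follows from \eqref{count} by dominated convergence.

ii) Near a boundary point take Rellich's analytic eigenvector $\phi_0$, which has
norm one on the diameter. The harmonic function $\log\|\phi_0\|+P$ vanishes on the
diameter and extends by reflection. Hence $\phi$ extends. The last identity holds
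because $R=k'\Pi$, with $\Pi$ orthogonal and $k'$ real.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2} i).}
The phases are well defined by Lemma~\ref{L5}. Let $u_n\to u$. Each compact subset
of $\Om$ lies in $\Om_n$ for large $n$. Locally on $\Om$ we can choose analytic
eigenvectors $\phi_n\to\phi$, so the densities of $\vk_n$ converge locally
uniformly.

Let $\zeta_n\in\Om_n$ and $\zeta_n\to\zeta\in\pa\Om$. Every limit point of
$k_n(\zeta_n)$ modulo $\Z$ is a characteristic value for $u$ and $\zeta$. By
Lemma~\ref{L2}~i), $m_n(\zeta_n)\to0$.

Fix $\lm\in\Om$. By the maximum principle, $G_n(\lm,\cdot)\le Cm_n$ outside a
small disc about $\lm$, with $C$ independent of $n$. Thus for large $n$ the
functions $G_n(\lm,\cdot)$ are uniformly small near each compact part of $\pa\Om$.
They are also majorized by $G_\bH(\lm,\cdot)$. Hence they converge to
$G(\lm,\cdot)$ in $\Om$.

By \eqref{count}, a thin neighborhood of a compact part of $\pa\Om$ and a
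neighborhood of infinity make uniformly small contributions to $P_n(\lm)$.
Therefore $P_n\to P$, locally boundedly in $\Om$. The harmonic functions
$\log\|\phi_n\|+P_n$ then converge locally uniformly. So the normalized
eigenvectors converge, up to constants, along $\gamma$. This gives
$\theta_\gamma(u_n)\to\theta_\gamma(u)$. \qed

\section{Uniqueness}

\subsection{Comparison of two potentials}
Let $u$ and $\wt u$ have the same spectrum and the same phases. By
Theorem~\ref{T1} they have the same $k$, $z$ and $\mu$. Take normalized
eigenvectors $\phi,\wt\phi$ near one point, and continue them together with the
transposed solutions $\phi^*,\wt\phi^*$ from Lemma~\ref{L1}. Put
\[
\Phi=-hz\,\lan E(\phi-\wt\phi),\,\phi^*-\wt\phi^*\ran .
\]
Continuation along a closed curve multiplies all four vectors by the same function
$e^{i\theta-inx}$ and replaces $k$ by $k+n$. This does not change $\Phi$. Thus
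$\Phi$ is single-valued and analytic in $\Om$. Orient $\pa\Om$ so that $\Om$ lies on
the left, and put $d(\lm)=\min\{1,\dist(\lm,\R\cup\Lambda)\}$.

\begin{lemma}\label{L6}
i) On $\pa\Om$ the form $\Phi\,d\lm$ is a non-negative measure $\nu$, and
\begin{equation}\label{nu}
d\nu=\|E^{1/2}(\phi-\wt\phi)\|^2\,|dz|,\qquad
\int\frac{d\nu}{1+|\lm|^2}<\infty .
\end{equation}

ii) In $\Om$ we have $|\Phi|\le C(1+|\lm|)^3d^{-2}(e^P+e^{\wt P})$.
\end{lemma}

\begin{proof}
i) We have $dz=-hz\,dk$, and $dz>0$ along $\pa\Om$, since $\Im z>0$ in $\Om$.
Lemma~\ref{L5}~ii) gives the formula for $\nu$. In the same way \eqref{ids} gives
$d\mu=\|E^{1/2}\phi\|^2dz=\|E^{1/2}\wt\phi\|^2dz$. Hence $d\nu\le4\,d\mu$.

Extend $m$ by zero outside $\Om$. It is then subharmonic in $\C$, with
$\Delta m=d\mu$ and $0\le m\le|\lm|+\pi/h$. By Jensen's formula, the mass of
$d\mu$ in $|\lm|\le r$ is $O(r)$. This proves \eqref{nu}.

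ii) By \eqref{im}, each of the four vectors $f$ satisfies
$|z|\,\|E^{1/2}f\|^2=m\|f\|^2/\sin hv$. Moreover, $\|\phi\|\le1$ and
$\|\phi^*\|=\|R\|e^P\le Ce^P/d$, and similarly for $\wt u$. So it suffices to show
that $\sin hv\ge cd(1+|\lm|)^{-2}$.

The function $v$ is positive and harmonic in $\C_+$, so there
$v\ge c\Im\lm\,(1+|\lm|)^{-2}$. Below the real axis, $v>|\Im\lm|$ by \eqref{vm}.
Finally, $\pi/h-v$ is positive and superharmonic in $\bH$, so it is at least
$cY(\lm)(1+|\lm|)^{-2}$.
\end{proof}

\subsection{The Cauchy formula}
Fix $\zeta_0$ below the line $\Lambda$, and put
\[
K(\zeta)=\frac1{2\pi i}\int_{\pa\Om}
\Big(\frac1{\lm-\zeta}-\frac1{\lm-\zeta_0}\Big)d\nu(\lm).
\]

\begin{lemma}\label{L7}
We have $\Phi=K$ in $\Om$.
\end{lemma}

\begin{proof}
Extend $\Phi$ by zero below $\Lambda$. The form $\Phi\,d\lm$ is analytic up to
$\pa\Om$ in the coordinate $k$. By the local Cauchy formula, $f=\Phi-K$ extends to
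an entire function. From \eqref{nu} we get
$|K(\zeta)|\le C(1+|\zeta|)^2/d(\zeta)$ and $K(-iy)=o(y)$ as $y\to+\infty$.

Extend $P$ and $\wt P$ by zero. Lemma~\ref{L6}~ii) yields
\[
\log^+|f|\le P+\wt P+C\log\frac{2+|\lm|}{d(\lm)} .
\]
Average this over the disc with center $\zeta$ and radius $|\zeta|$.
Subharmonicity and \eqref{means} give $\log^+|f(\zeta)|=o(|\zeta|)$. Thus $f$ has
zero exponential type.

On a horizontal line below $\Lambda$ the function $f=-K$ grows at most
polynomially. By the Phragm\'en--Lindel\"of theorem, $f$ is a polynomial. Since
$f(-iy)=o(y)$ and $f(\zeta_0)=0$, we have $f=0$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T2} ii).}
Let $\lm=iy$, choose the branch of $k$ as in Lemma~\ref{L3}, and let $b(y)$ be the
ratio of the zeroth Fourier coefficients of $\wt\phi$ and $\phi$. We are free to
multiply $\wt\phi$ by a constant of modulus one. So we may assume that
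$\arg b(y)\to0$ along a sequence $y\to\infty$. By \eqref{ids} and Lemma~\ref{L3},
\[
\Phi(iy)=2+o(1)-b(1+o(1))-b^{-1}(1+o(1)).
\]
Since $|b|+|b|^{-1}\ge2$, we get $\limsup\Re\Phi(iy)\le0$ along this sequence.

On the other hand, Lemma~\ref{L7} gives, for all $y>0$,
\[
2\pi\Re\Phi(iy)=\int\frac{y-\Im\lm}{|\lm-iy|^2}\,d\nu
+\int\frac{\Im\lm-\Im\zeta_0}{|\lm-\zeta_0|^2}\,d\nu .
\]
Both integrands are positive, and the second integral does not depend on $y$.
Hence $\nu=0$, that is, $\phi=\wt\phi$ on $\pa\Om$. By Lemma~\ref{L2}~iii),
$(u-\wt u)\phi=0$ for a complete system of eigenvectors of $L(0)$. Their span is
dense in the form domain $X$, so $u=\wt u$. \qed

\section{Evolution of the phases}

\subsection{The Lax pair}
Let $u(t)$ be a smooth solution of \eqref{ilw}. Put
\[
V=-Du-D\coth(\delta D)u,\qquad
B=-i\big((D-\mu)^2+V\big),\qquad B_1=-i\big((D-\mu)^2+EV\big),
\]
where $V$ and $EV$ act by multiplication. We have $V-EV=-2Du$ and $\Im V=u_x$. The
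function $V$ is analytic in $0<\Im x<h$ and smooth up to the boundary. By
bootstrapping, the same holds for the eigenvectors of $L(k)$. On such functions $E$
is the shift $x\mapsto x+ih$, so $B_1E=EB$. Direct calculation gives
\begin{equation}\label{lax}
B_1A-AB=i\big(D^2u+D(u^2)+DV\big)=-u_t=A_t ,
\end{equation}
where $k$ and $\lm$ are fixed. Write
$\lan f\ran_\phi=\lan f\phi,\phi\ran/\|\phi\|^2$.

\begin{lemma}\label{L8}
For a smooth solution, $\sigma$ and $k(\lm)$ do not depend on $t$. Each locally
analytic eigenvector at $t=0$ extends to an eigenvector $\phi(t,\lm)\ne0$, analytic
in $\lm$, such that $\phi_t=B\phi$. Moreover,
\begin{equation}\label{rate}
\pa_t\log\|\phi\|=2m^2\cot hv-2m\lan u\ran_\phi+\lan u_x\ran_\phi ,
\end{equation}
and $\lan u_x\ran_\phi$ tends to zero at each point of $\pa\Om$.
\end{lemma}

\begin{proof}
Let $\lm\in\C_+$. Differentiate $A\phi=0$ in $t$ and pair with $\phi^*$. By
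\eqref{lax}, $k_t=-\lan A_t\phi,\phi^*\ran=0$. The set $\sigma$ consists of the
real points where $v$ tends to zero from above, so it is conserved too.

Let $\phi_0(t,\lm)$ be any eigenvector which is smooth in $t$ and analytic in $\lm$.
Then \eqref{lax} gives $A(\pa_t-B)\phi_0=0$. Hence $(\pa_t-B)\phi_0=\beta\phi_0$
with a scalar analytic $\beta$, and we take $\phi=\phi_0\exp(-\int_0^t\beta)$. Next,
\[
\pa_t\log\|\phi\|=\Re\lan B\ran_\phi
=-2m\lan D-\Re\mu\ran_\phi+\lan u_x\ran_\phi .
\]
The real part of $\lan A\phi,\phi\ran=0$ and \eqref{im} give
$\lan D-\Re\mu\ran_\phi=\lan u\ran_\phi-m\cot hv$. This proves \eqref{rate}. On
$\pa\Om$ the operator $A$ is symmetric, and $u_x=-i[D,A]$, so
$\lan u_x\ran_\phi=0$ there.
\end{proof}

\subsection{Linearization}

\begin{lemma}\label{L9}
For a smooth solution and a closed curve $\gamma\subset\Om$, the function
$t\mapsto\theta_\gamma(u(t))-\theta_\gamma(u(0))\in\T$ is additive.
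\end{lemma}

\begin{proof}
Let $P_t$ correspond to $u(t)$. Let $\phi(0)$ be normalized, and let $\phi(t)$ be
given by Lemma~\ref{L8}. Then
\[
H_t=\log\|\phi(t)\|+P_t=\log\frac{\|\phi(t)\|}{\|\phi(0)\|}+P_t-P_0
\]
is a single-valued harmonic function in $\Om$. Let $H_t^*$ be its harmonic
conjugate. Then $e^{-H_t-iH_t^*}\phi(t)$ is normalized for $u(t)$.

The shift $k\mapsto k+1$ conjugates $B$ by $e^{ix}$, as it does $A$. So
$e^{ikx}\phi(t)$ and $e^{ikx}\phi(0)$ have the same monodromy. Therefore
\[
\theta_\gamma(u(t))-\theta_\gamma(u(0))=-\oint_\gamma dH_t^* ,
\]
and it suffices to prove that $H=H_{t+t'}-H_t-H_{t'}$ vanishes.

The first term in \eqref{rate} does not depend on time and cancels in $H$. Hence
\[
H=mf_1+f_2+P_{t+t'}-P_t-P_{t'}+P_0 ,
\]
where $f_1$ and $f_2$ are bounded in $\Om$, and $f_2$ tends to zero on $\pa\Om$. By
Lemma~\ref{L3}, at $\lm=iy$ the quantity $\lan u\ran_\phi$ tends to the mean of $u$,
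which is conserved. Thus $f_1(iy)\to0$.

For suitable $C,C'$ the subharmonic function $|H|-Cm-C'$ is majorized by a Green
potential on $\Om$, so it is non-positive. Since $H$ tends to zero on $\pa\Om$, the
maximum principle for functions bounded above gives $|H|\le Cm$.

In $\C_+$ the harmonic functions $Cm\pm H$ are non-negative, and their sum is
$2C(\Im\lm+v)$ with $v$ bounded. The Herglotz representation yields
$H=a\Im\lm+O(1)$ in $\C_+$ for a constant $a$. The relation $f_1(iy)\to0$ and the
second estimate in \eqref{means} force $a=0$. In the rest of $\Om$ we have
$m\le\pi/h$. So $H$ is bounded in $\Om$ and vanishes on $\pa\Om$, whence $H=0$.
\end{proof}

\subsection{Almost periodicity}\ \smallskip

\noindent{\bf Proof of Theorem \ref{T3}.}
i) Take smooth $u_n(0)\to u(0)$ in $H^s$. By (A), $u_n(t)\to u(t)$ for each $t$. For
$\lm\in\C_+$ the multiplier $\tau(\lm)$ is continuous in the potential. So
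Lemma~\ref{L8} shows that $\tau$, and hence $\sigma$, is conserved.

By Theorem~\ref{T2}~i) and Lemma~\ref{L9}, the function
$t\mapsto\theta_j(u(t))-\theta_j(u(0))$ is a continuous homomorphism $\R\to\T$. It
therefore equals $\omega_jt$ for some real $\omega_j$.

ii) Let $\mathcal K$ be the closure of the orbit in $H^s$. If $s\le0$, then
$\mathcal K$ lies in the closure of the union of the orbits of $u_n(0)$, so it is
compact by (B). If $s>0$, it is compact by assumption. By continuity of $\tau$, all
potentials in $\mathcal K$ have the same spectrum.

By Theorem~\ref{T2}, the map $\Theta=(\theta_j)_{j\in J}:\mathcal K\to\T^J$ is
continuous and injective, where $\T^J$ carries the product topology. Hence it is a
homeomorphism onto its image, and
\[
u(t)=\Theta^{-1}\big(\Theta(u(0))+\omega t\big),\qquad \omega=(\omega_j)_{j\in J}.
\]
The image is a coset of the compact group $\overline{\{\omega t:t\in\R\}}$. A
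continuous function on a compact group, taken along a one-parameter subgroup, is
Bohr almost periodic. \qed

\end{document}
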